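\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\src}{\mathsf{src}}
\newcommand{\dst}{\mathsf{dst}}

\title{On the Space Usage of Approximate Distance Oracles\\ with Any Constant Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An approximate distance oracle (ADO) with stretch $\alpha$ estimates distances in an undirected $n$-vertex graph to within a factor of $\alpha$. The ADO of Thorup and Zwick uses $n^{1+O(1/\alpha)}$ space and has constant query time for constant $\alpha$. Whether sparse graphs need this much space is a long-standing question. The conditional space lower bounds of P\v{a}tra\c{s}cu, Roditty and Thorup stop below stretch $3$. The cell-probe bound $n^{1+\Omega(1/(\alpha t))}$ of Sommer, Verbin and Yu weakens with the query time $t$, and vanishes when $t$ is logarithmic. The recent tight bound of Kadria and Roditty applies only to pivot-based ADOs.

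We prove a space lower bound for arbitrary ADOs at every constant stretch. Under the set-intersection hypothesis, an ADO with stretch $\alpha$ and constant query time cannot use $O(n^{1+\gamma})$ space for any $\gamma<1/(30\alpha+11)$. This holds even for unweighted graphs of maximum degree $3$, and even if a constant additive error is allowed. Under the version of the hypothesis for subpolynomial query time, the same bound holds for query time $n^{o(1)}$. So, conditionally, the optimal space for sparse graphs is $n^{1+\Theta(1/\alpha)}$.

The proof builds on the reduction that Kopelowitz, Korin and Roditty used for stretch below $2$, which glues together one butterfly graph per element. We twist each butterfly in a different way, so that switching between them does not yield a short path.
\end{abstract}

\section{Introduction}\label{sec:intro}

A graph with $n$ vertices and $m=O(n)$ edges fits in linear space, but finding a distance in it takes a graph search. A table of all distances gives immediate answers, but has quadratic size. This paper asks how much space immediate answers require when any constant factor of error is acceptable.

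\paragraph{Approximate distance oracles.}
Let $d(u,v)$ denote the distance between $u$ and $v$ in an undirected graph. An \emph{approximate distance oracle} (ADO) with \emph{$(\alpha,\beta)$-stretch} is a data structure that answers a query $(u,v)$ with a number between $d(u,v)$ and $\alpha\cdot d(u,v)+\beta$. When $\beta=0$ we speak of \emph{stretch $\alpha$}. For every integer $k\ge1$, Thorup and Zwick~\cite{TZ} gave an ADO with stretch $2k-1$, space $O(kn^{1+1/k})$ and query time $O(k)$. They also showed that this space is needed under the girth conjecture of Erd\H{o}s. Their lower bound counts the edges of a dense graph, so it never exceeds $\Omega(m)$.

\paragraph{ADO for sparse graphs.}
The best known ADOs with constant query time for sparse graphs lie on the curve $\tilde O(m^{1+2/(\alpha+1)})$~\cite{TZ,PR,PRT}.\footnote{The notation $\tilde O$ and $\tilde\Omega$ hides polylogarithmic factors.} Sommer, Verbin and Yu~\cite{SVY} proved that stretch $\alpha$ and query time $t$ require $n^{1+\Omega(1/(\alpha t))}/\log n$ space in the cell-probe model. This leaves room for an ADO of one fixed stretch whose space exponent tends to $1$ as the constant $t$ grows. It even leaves room for linear space, constant stretch and logarithmic query time. Kadria and Roditty~\cite{KR} recently showed, under a girth conjecture, that the curve is optimal among \emph{pivot-based} $1$-hop ADOs. They describe the same question for general ADOs as a central open question.

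\paragraph{Conditional lower bounds and set-intersection.}
The remaining space lower bounds for general ADOs with constant query time come from the following problem.

\begin{problem}\label{prob:si}
Store sets $S_1,\dots,S_N\subseteq X$ so that, given $i$ and $j$, one can decide whether $S_i\cap S_j=\emptyset$.
\end{problem}

\begin{hypothesis}[\cite{PR}; see also \cite{CP,GKLP}]\label{hyp:const}
There is a constant $c$ such that, for $|X|=\log^cN$, every data structure for Problem~\ref{prob:si} with constant query time uses $\tilde\Omega(N^2)$ space.
\end{hypothesis}

Under Hypothesis~\ref{hyp:const}, stretch below $2$ requires essentially quadratic space~\cite{PR,CP}. Kopelowitz, Korin and Roditty~\cite{KKR} extended this to graphs of small maximum degree. Using a variant of the hypothesis for random sets, P\v{a}tra\c{s}cu, Roditty and Thorup~\cite{PRT} proved bounds that match the curve at stretches approaching $3$ from below. Abboud, Bringmann, Khoury and Zamir~\cite{ABKZ} explain why that approach cannot pass $3$, an obstacle that they call the \emph{short cycle barrier}. They overcome it for the \emph{preprocessing time} of an ADO. For space, the barrier has remained in place (see the survey of known bounds in~\cite{KR}).

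\subsection{Main results: Can a large constant stretch buy near-linear space?}

We show that it cannot. Moreover, the tradeoff of Thorup and Zwick has the right form for sparse graphs.

\begin{theorem}\label{thm:const}
Let $\alpha\ge1$, $\beta\ge0$ and $\gamma<\frac1{30\alpha+11}$ be constants. Assuming Hypothesis~\ref{hyp:const}, there is no $(\alpha,\beta)$-stretch ADO with constant query time and $O(n^{1+\gamma})$ space, even for unweighted $n$-vertex graphs of maximum degree $3$.
\end{theorem}

The exponent does not depend on the number of probes, and nothing is assumed about the structure of the ADO or its preprocessing time. Since our reduction makes a single distance query, it also applies to slower ADOs, given the corresponding assumption on set intersection.

\begin{hypothesis}\label{hyp:subpoly}
For every constant $\varepsilon>0$, no data structure for Problem~\ref{prob:si}, on sets of total size $N$ over an arbitrary universe, has $O(N^{2-\varepsilon})$ space and $N^{o(1)}$ query time.
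\end{hypothesis}

Hypothesis~\ref{hyp:subpoly} follows from the case $T=N^{o(1)}$ of the Strong SetDisjointness conjecture of Goldstein, Kopelowitz, Lewenstein and Porat~\cite{GKLP}, which asks for $\tilde\Omega(N^2/T^2)$ space at query time $T$. We do not use that conjecture for polynomial $T$ (see Section~\ref{sec:related}).

\begin{theorem}\label{thm:subpoly}
Assuming Hypothesis~\ref{hyp:subpoly}, the conclusion of Theorem~\ref{thm:const} holds for ADOs with $n^{o(1)}$ query time.
\end{theorem}

Some bound on the query time is necessary, since sparse graphs have ADOs with stretch $3$, near-linear space and query time about $\sqrt n$~\cite{AGH}. Together with~\cite{TZ}, our theorems conditionally determine the optimal space as $n^{1+\Theta(1/\alpha)}$. They do not determine the constant in the exponent, and for $\alpha<3$ the exponents of~\cite{PR,PRT} are larger than ours.

\subsection{Organization}
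Section~\ref{sec:overview} outlines the reduction and Section~\ref{sec:related} discusses further related work. Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:lemmas} constructs the linear maps that define our graph. Section~\ref{sec:lower} builds the graph and proves both theorems. Section~\ref{sec:conclusion} concludes.

\subsection{Overview of Results and Techniques}\label{sec:overview}

Both theorems follow from one unconditional statement.

\begin{lemma}\label{lem:reduction}
Let $\alpha\ge1$, $\beta\ge0$ and $0\le\gamma<\frac1{30\alpha+11}$ be constants, and let $t$ be a nondecreasing function. Suppose that every unweighted $n$-vertex graph of maximum degree at most $3$ has an $(\alpha,\beta)$-stretch ADO with $O(n^{1+\gamma})$ space and query time $t(n)$. Then there is a constant $\varepsilon>0$ such that Problem~\ref{prob:si} with $|X|\le N^{\varepsilon}$ can be solved with $O(N^{2-\varepsilon})$ space and $O(t(N))$ query time.
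\end{lemma}

\paragraph{The butterfly reduction.}
Our starting point is the construction of Kopelowitz, Korin and Roditty~\cite{KKR}. They take one copy of a butterfly graph for every $x\in X$, and glue the copies along their first and last layers. A query $(i,j)$ then has $|X|$ parallel routes, one in each copy. Edges are removed so that the route in copy $x$ survives exactly when $x\in S_i\cap S_j$. The graph is much smaller than the number of queries, because every vertex remembers only some of the digits of $(i,j)$ and so serves many queries at once.

\paragraph{The challenge.}
This sharing also creates detours. Let $S_i$ and $S_j$ be disjoint, and let $x\in S_i$ and $x'\in S_j$. A path can leave the source in copy $x$, return to the first layer at some other set that contains both $x$ and $x'$, and finish in copy $x'$. Such paths limit the gap in~\cite{KKR} to $2$. We cannot avoid them by removing short cycles from the graph. The sets are arbitrary, so a typical query may have many surviving routes, and any two of them form a short cycle.

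\paragraph{Twisting the butterflies.}
We keep these cycles and arrange that, near almost every query, they account for all short cycles. We make three changes to the construction.
\begin{enumerate}
\item A vertex forgets only a small part of $(i,j)$. Each \emph{star} vertex serves $g$ queries, where $g$ is a small power of $N$, and it still knows one of $i$ and $j$ completely.
\item Membership is tested four times along each route, alternately in $S_i$ and in $S_j$. Hence a route that is mostly present is entirely present.
\item What a vertex forgets depends on the copy, on the layer and on the query. Consecutive layers of one copy must be compatible, so that they can be connected with few edges. Apart from that, the layers behave like independent generators of a group.
\end{enumerate}
Now let $P$ be a short path between the two terminals of a typical query, and suppose that $P$ uses routes of other queries. The third change forces $P$ to go almost all the way around a cycle formed by two routes of a single query. By the second change, that whole cycle is present. So $P$ could have gone around the other way, and is not a shortest path. A gap of $\alpha$ is obtained with $g^{O(\alpha)}$ queries and a graph that is smaller by a factor of about $g$. This gives the exponent $1+\Omega(1/\alpha)$.

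\subsection{Additional related work}\label{sec:related}

Butterfly graphs were used for data structure lower bounds by P\v{a}tra\c{s}cu~\cite{Pat}. Abboud et al.~\cite{ABKZ} proved that stretch $\alpha$ and $m^{o(1)}$ query time require $m^{1+\Omega(1/\alpha)}$ preprocessing time under the 3SUM or APSP hypothesis, and the constant was improved under 3SUM in~\cite{ABF,JX}. These results do not bound space. Both hypotheses were recently refuted by Alman and Vassilevska Williams~\cite{AV}. The same paper gives a set intersection data structure that, for $|X|\le N^{1/18}$, has $O(N^2/|X|^{0.063})$ preprocessing time and $O(|X|^{0.437})$ query time, together with other tradeoffs of this form. Its savings are polynomial in $N$ only when its query bound is too, so these bounds contradict neither of our hypotheses.

Several of our tools are adapted from group theory, although we prove everything that we need. The maps in Section~\ref{sec:lemmas} represent a graph product of groups~\cite{Green} by transvections, in the style of the Tits representation and of Humphries~\cite{Hum}. Lemma~\ref{lem:nontrivial} is a leading-term argument like those for the Magnus embedding of partially commutative groups~\cite{DK}. Our infrastructure graph is modeled on right-angled buildings~\cite{Davis}, and the shortcut in Lemma~\ref{lem:gap} is a form of Dehn's algorithm from small cancellation theory~\cite{LS}.

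\section{Preliminaries}\label{sec:prelim}

Space is measured in words of logarithmic length. The reduction is valid both in the word RAM and in the cell-probe model. The distance between disconnected vertices is $\infty$. Constants hidden by asymptotic notation may depend on $\alpha$, $\beta$ and $\gamma$.

We use the Schwartz--Zippel lemma~\cite{Schwartz,Zippel}: a nonzero polynomial of total degree at most $\ell$ over a finite field $\F$ vanishes at a uniformly random point with probability at most $\ell/|\F|$. We also use static dictionaries with linear space and constant worst-case lookup time~\cite{FKS}.

\paragraph{The label graph.}
Let $X\neq\emptyset$. The graph $\Theta$ has two terminals $\src$ and $\dst$ and, for each $x\in X$, a \emph{branch}
\[
\src,\ (x,1),\ (x,2),\ (x,3),\ (x,4),\ \dst ,
\]
which is a path with five edges. We call the vertices of $\Theta$ \emph{labels}, and write $\theta=4|X|+2$ for their number. The \emph{row labels} are $\src$, $(x,2)$ and $(x,4)$. The \emph{column labels} are $(x,1)$, $(x,3)$ and $\dst$. We write $\Gamma(v)$ for the set of neighbors of $v$ in $\Theta$, and $\Gamma[v]=\Gamma(v)\cup\{v\}$. Labels $v$ and $w$ \emph{conflict} if $w\notin\Gamma[v]$.

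\begin{observation}\label{obs:theta}
The graph $\Theta$ is bipartite, with the row labels on one side and the column labels on the other. In particular, distinct labels on the same side conflict. Every simple path from $\src$ to $\dst$ is a branch. Every cycle is the union of two branches and has $10$ vertices.
\end{observation}

\paragraph{Queries and words.}
Let $L$ be a positive integer and let $g\ge2$ be a power of two. Let $\F$ be the field whose order is the least power of two that is at least $(g\theta)^{L+2}$. Fix an additive subgroup $K\subseteq\F$ of size $g$. A \emph{query} is a vector $q=(i,j)$ in $Q=\F^3\times\F^3$. We call $i$ its \emph{row} and $j$ its \emph{column}.

A \emph{word} is a sequence $(v_1,a_1),\dots,(v_\ell,a_\ell)$, where each $v_r$ is a label and each $a_r\in K\setminus\{0\}$. It is \emph{reduced} if between every two positions with the same label $v$ there is a position whose label conflicts with $v$.

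\section{Useful Lemmas}\label{sec:lemmas}

We associate a group of linear maps on $Q$ with each label. The groups of adjacent labels will commute, and no short reduced word will fix a typical query.

\begin{lemma}\label{lem:forms}
There are nonzero vectors $e_v\in Q$ and linear forms $\lambda_v:Q\to\F$, one for each label $v$, such that:
\begin{enumerate}
\item $e_v\in\{0\}\times\F^3$ for row labels, and $e_v\in\F^3\times\{0\}$ for column labels;
\item $\lambda_v(e_w)=0$ if and only if $w\in\Gamma[v]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first place the column labels at distinct points of the projective plane of $\F^3\times\{0\}$. Put all labels $(x,1)$ on one line $\ell_0$. Then add the other column labels one at a time, each avoiding $\ell_0$ and every line through two earlier points. This is possible since $|\F|\ge\theta^2$, so the forbidden lines cover at most $|\F|(|\F|+1)$ points. Now every collinear triple of chosen points lies on $\ell_0$.

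For every label $v$ there is a line whose chosen points are exactly the column labels in $\Gamma[v]$. For $v=\src$ it is $\ell_0$. Any other row label has exactly two neighbors, not both on $\ell_0$, and we take the line through them. For a column label $v$, we take one of the $|\F|+1$ lines through $v$ that misses the other chosen points.

Let $e_w$ be a vector representing the point of the column label $w$. Define $\lambda_v$ on $\F^3\times\{0\}$ to be a form whose kernel is the line chosen for $v$. Reversing all branches is an automorphism of $\Theta$ that exchanges the two sides. So the same construction gives $e_w$ for the row labels and defines each $\lambda_v$ on $\{0\}\times\F^3$.
\end{proof}

Let $E_v$ be the linear map $q\mapsto\lambda_v(q)e_v$. By Lemma~\ref{lem:forms}, a product $E_{v_h}\cdots E_{v_1}$ is nonzero if and only if every two consecutive labels in it conflict. (Each $\lambda_v$ is nonzero, since every label conflicts with some label.) Take two parameters $z_R$ and $z_C$, and put $z_v=z_R$ for row labels and $z_v=z_C$ for column labels. For $a\in K$ define
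\[
T_v(a)=I+a\,z_vE_v .
\]
The \emph{map} of a word $(v_1,a_1),\dots,(v_\ell,a_\ell)$ is $T_{v_\ell}(a_\ell)\cdots T_{v_1}(a_1)$.

\begin{lemma}\label{lem:nontrivial}
Let $M$ be the map of a nonempty reduced word. Then $M-I$ is nonzero as a matrix of polynomials in $z_R$ and $z_C$.
\end{lemma}

\begin{proof}
A \emph{chain} is a nonempty increasing sequence of positions in the word in which consecutive labels conflict. When we expand the product, the nonzero terms of $M-I$ correspond exactly to the chains. A chain with $\rho$ row labels and $\kappa$ column labels contributes a nonzero matrix times $z_R^\rho z_C^\kappa$. It therefore suffices to show that, among the longest chains, only one has the largest number of row labels.

Let the \emph{height} of a position be the length of a longest chain that ends there. Consider positions $r<r'$ whose labels are on the same side of $\Theta$. If the labels differ, they conflict, so the height of $r'$ exceeds that of $r$. If the labels are equal, a position between them conflicts with both, so the height of $r'$ exceeds that of $r$ by at least two. We conclude that:
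\begin{enumerate}
\item[(a)] each height has at most one row position and at most one column position;
\item[(b)] the row positions of heights $h$ and $h+1$, if both exist, form a chain.
\end{enumerate}
In a longest chain, the $h$-th position has height exactly $h$. By (a), such a chain is determined by the set of heights at which it uses the row position.

Given two longest chains, form the sequence that takes, at each height, the row position if either chain uses it, and the column position otherwise. Consider two consecutive entries of this sequence. If both are row positions, they form a chain by (b). Otherwise one of them is a column position, which both chains use, and so the two entries are consecutive in one of the chains. Hence the sequence is again a longest chain. Its set of row heights is the union of the two given sets. It follows that the longest chain with the most row labels is unique.
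\end{proof}

For given values $z_R,z_C\in\F$, call a query $q$ \emph{bad} if it is fixed by the map of some nonempty reduced word of length at most $L+1$. Otherwise $q$ is \emph{good}.

\begin{lemma}\label{lem:bad}
There are $z_R,z_C\in\F$ for which at most $2(L+2)|Q|/g$ queries are bad.
\end{lemma}

\begin{proof}
Choose $z_R$, $z_C$ and $q$ independently and uniformly. Let $M$ be the map of a nonempty reduced word of length at most $L+1$. By Lemma~\ref{lem:nontrivial}, some coordinate of $(M-I)q$ is a nonzero polynomial in $z_R$, $z_C$ and the coordinates of $q$. Its degree is at most $L+2$, so $\Pr[Mq=q]\le(L+2)/|\F|$. There are at most $2(g\theta)^{L+1}$ such words, and $|\F|\ge(g\theta)^{L+2}$. Thus $q$ is bad with probability at most $2(L+2)/g$, and the lemma follows by averaging.
\end{proof}

From now on we fix these values, and let $H_v=\{T_v(a):a\in K\}$. Since $E_vE_w=0$ for $w\in\Gamma[v]$, the next observation is immediate.

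\begin{observation}\label{obs:groups}
Each $H_v$ is a group, with $T_v(a)T_v(a')=T_v(a+a')$. If $v$ and $w$ are adjacent, then $H_v$ and $H_w$ commute elementwise, so $H_vH_w$ is a group. The maps in $H_v$ preserve the row of a query if $v$ is a row label, and preserve its column if $v$ is a column label.
\end{observation}

\section{Conditional Lower Bounds}\label{sec:lower}

\subsection{A Graph with an Arbitrarily Large Gap}

In this subsection we are given sets $A_i\subseteq X$ and $B_j\subseteq X$ for all $i,j\in\F^3$. The query $q=(i,j)$ asks whether $A_i$ intersects $B_j$.

\paragraph{The infrastructure graph.}
The bipartite graph $\mathcal L$ has two kinds of vertices. For each label $v$ and each orbit $H_vq$, it has a \emph{star} $[v,q]$ with label $v$. For each edge $vw$ of $\Theta$ and each orbit $H_vH_wq$, it has a \emph{junction} $[vw,q]$ with label $\{v,w\}$. For every query $q$ and every $w\in\Gamma(v)$, the star $[v,q]$ is joined to the junction $[vw,q]$. As $H_vq\subseteq H_vH_wq$, a star with label $v$ is adjacent to exactly one junction with label $\{v,w\}$.

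\begin{lemma}\label{lem:size}
The graph $\mathcal L$ has $O(L\theta|Q|/g)$ vertices and edges.
\end{lemma}

\begin{proof}
Words of length one are reduced, so an $H_v$-orbit that contains a good query has exactly $g$ elements. By Lemma~\ref{lem:bad}, there are $O(L|Q|/g)$ stars with each label. A star with label $v$ has degree $|\Gamma(v)|$, and these degrees sum to $10|X|$ over all labels. Finally, every junction is adjacent to a star.
\end{proof}

\paragraph{Constructing $G$.}
Stars with label $\src$ or $\dst$ are always \emph{open}. For $q=(i,j)$, the stars $[(x,2),q]$ and $[(x,4),q]$ are open if $x\in A_i$, and the stars $[(x,1),q]$ and $[(x,3),q]$ are open if $x\in B_j$. By Observation~\ref{obs:groups}, this does not depend on which query represents the star. The graph $G$ is obtained from $\mathcal L$ by removing the edges of all stars that are not open.

\begin{observation}\label{obs:all}
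Let $q=(i,j)$ and $x\in X$. If $[(x,s),q]$ is open for some odd $s$ and for some even $s$, then $x\in A_i\cap B_j$, and $[v,q]$ is open for every label $v$ on the branch of $x$.
\end{observation}

\begin{lemma}\label{lem:gap}
Let $q=(i,j)$, and let $\delta$ be the distance in $G$ between $[\src,q]$ and $[\dst,q]$.
\begin{enumerate}
\item If $A_i\cap B_j\ne\emptyset$, then $\delta\le10$.
\item If $A_i\cap B_j=\emptyset$ and $q$ is good, then $\delta\ge2L+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in A_i\cap B_j$, then the stars and junctions of $q$ along the branch of $x$ form a path of length $10$ in $G$. This proves the first part.

For the second part, $\delta$ is even or infinite because $G$ is bipartite. Suppose that
\[
P=(y_0,J_1,y_1,\dots,J_\ell,y_\ell),\qquad \ell\le L,
\]
is a shortest path from $y_0=[\src,q]$ to $y_\ell=[\dst,q]$. Each $y_r$ is an open star and each $J_r$ is a junction. Let $v_r$ be the label of $y_r$, and write the label of $J_r$ as $\{v_r,w_r\}$. Note that $v_{r-1}\in\{v_r,w_r\}$.

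\paragraph{The word of the path.}
We define queries $q_0=q,q_1,\dots,q_\ell$ with $y_r=[v_r,q_r]$. Given $q_{r-1}$, we have $J_r=[v_rw_r,q_{r-1}]$. The star $y_r$ is an $H_{v_r}$-orbit inside $H_{v_r}H_{w_r}q_{r-1}$. So there is $a_r\in K$ such that $q_r=T_{w_r}(a_r)q_{r-1}$ satisfies $y_r=[v_r,q_r]$. We say that step $r$ \emph{moves} $w_r$ if $a_r\ne0$. Since $y_r\neq y_{r-1}$, for $1\le r\le\ell$ we have:
\begin{equation}\label{eq:still}
\text{if step $r$ moves nothing, then $q_r=q_{r-1}$ and $v_r\in\Gamma(v_{r-1})$.}
\end{equation}
Since $[\dst,q_\ell]=[\dst,q]$, we can add a last step $\ell+1$, with $w_{\ell+1}=\dst$ and $T_{\dst}(a_{\ell+1})q_\ell=q$. The pairs $(w_r,a_r)$ with $a_r\ne0$ form a word of length at most $L+1$ whose map fixes $q$. As $q$ is good, this word is either empty or not reduced.

If it is empty, then by~\eqref{eq:still} all $q_r$ equal $q$, and $v_0,\dots,v_\ell$ is a walk in $\Theta$ from $\src$ to $\dst$. Its labels are distinct because the stars $y_r$ are distinct. Hence it is the branch of some $x$, and $x\in A_i\cap B_j$ by Observation~\ref{obs:all}. This is a contradiction.

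So the word is not reduced. That is, there are steps $f<f'$ that move the same label $v$, such that no step between them moves a label outside $\Gamma[v]$. We have
\begin{equation}\label{eq:back}
v_{f'-1}\in\Gamma[v].
\end{equation}
Indeed, if $f'\le\ell$, then $v_{f'-1}$ and $v$ both belong to the label of $J_{f'}$. If $f'=\ell+1$, then $v_{f'-1}=\dst=v$.

\paragraph{The path leaves $\Gamma[v]$.}
Let $u=v_f$, so that $J_f$ has label $\{u,v\}$. We have $f<\ell$, since otherwise $f'=\ell+1$ and $u=\dst=v$. The junctions $J_f$ and $J_{f+1}$ are distinct neighbors of $y_f$, so their labels differ. Thus $J_{f+1}$ has label $\{u,u'\}$ with $u'\ne v$. Since $\Theta$ is bipartite, $u'\notin\Gamma[v]$. In particular $w_{f+1}\ne v$, and so $f+1<f'$.

If $v_{f+1}$ were $u$, then by~\eqref{eq:still} step $f+1$ would move $u'$, which is not allowed. So $v_{f+1}=u'$ and $w_{f+1}=u$. Let $p=q_{f+1}$, which lies in $H_uq_f$. Then
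\[
J_f=[uv,p],\qquad y_f=[u,p],\qquad y_{f+1}=[u',p].
\]

\paragraph{The path returns along the routes of $p$.}
Since $v_{f+1}\notin\Gamma[v]$, it follows from~\eqref{eq:back} that $f+2\le f'-1$ and that the label of $J_{f'-1}$ meets $\Gamma[v]$. Let $r$ be the least index with $f+2\le r\le f'-1$ for which the label of $J_r$ meets $\Gamma[v]$. The junctions $J_{f+2},\dots,J_{r-1}$ have labels disjoint from $\Gamma[v]$, so these steps move nothing. By~\eqref{eq:still}, $q_{f+1}=\dots=q_{r-1}=p$. Since the stars of $P$ are distinct, $v_{f+1},\dots,v_{r-1}$ is a simple path in $\Theta$ that avoids $\Gamma[v]$. Moreover, $J_r=[v_{r-1}u'',p]$ for some $u''\in\Gamma[v]$. As $v_{r-1}$ is not adjacent to $v$, in fact $u''\in\Gamma(v)$.

\paragraph{The shortcut.}
If $u''=u$, then $J_r$ is adjacent in $G$ to $y_f=[u,p]$. Since $r\ge f+2$, this contradicts the choice of $P$ as a shortest path.

Otherwise $v,u,v_{f+1},\dots,v_{r-1},u''$ is a cycle of $\Theta$. By Observation~\ref{obs:theta}, it consists of two branches and $r-f=8$. For each label $w$ on this cycle other than $v$ and $u''$, the star $[w,p]$ lies on $P$ and is open. The two excluded labels are adjacent, so one is a row label and the other is a column label. Each branch has two inner labels of each kind. Hence Observation~\ref{obs:all} applies to $p$ on both branches, and the stars $[v,p]$ and $[u'',p]$ are open as well. Therefore
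\[
J_f=[uv,p],\quad[v,p],\quad[vu'',p],\quad[u'',p],\quad[v_{r-1}u'',p]=J_r
\]
is a path of length $4$ in $G$. But $P$ uses $2(r-f)=16$ edges between $J_f$ and $J_r$. This contradiction completes the proof.
\end{proof}

\subsection{From the Graph to a Data Structure}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Set
\[
L=\lfloor5\alpha\rfloor,\qquad D=6(L+2),\qquad\eta=1-(D-1)\gamma,\qquad\varepsilon=\frac{\eta}{10D}.
\]
Since $D-1\le30\alpha+11$, we have $0<\eta\le1$. Assume that $N$ is large, and let $g$ be the largest power of two that is at most $N^{1/(2D)}$. We have $\theta=O(N^\varepsilon)$ and $(g\theta)^D\le|Q|\le64(g\theta)^D$. Hence $|Q|=\Omega(N^{1/2})$ and $|Q|=O(N^{0.6})$.

Divide $S_1,\dots,S_N$ into groups of $|\F|^3$ sets, padding the last group with empty sets, and index each group by $\F^3$. A \emph{block} is an ordered pair of groups. There are $O(N^2/|Q|)$ blocks. For each block we build the graph $G$, taking the sets $A_i$ from its first group and the sets $B_j$ from its second. The graph $\mathcal L$ and the set of bad queries are the same for all blocks.

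\paragraph{Reducing the degree.}
Let $h=O(\log N)$ be the ceiling of the binary logarithm of the number of edges of $\mathcal L$. Replace each vertex of $G$ by a rooted binary tree of depth at most $h$ with one leaf per incident edge. An isolated vertex is kept as a lone root. Replace each edge by a path of $W$ edges between the two corresponding leaves. The resulting graph $G'$ has maximum degree at most $3$. If two vertices are at distance $\delta$ in $G$, then their roots are at distance between $W\delta$ and $(W+2h)\delta$ in $G'$. Since $2L+2>10\alpha$, we can choose $W=O(\log N)$ such that
\begin{equation}\label{eq:W}
10\alpha(W+2h)+\beta<(2L+2)W .
\end{equation}
By Lemma~\ref{lem:size}, $G'$ has $n=O(\theta|Q|\log N/g)$ vertices, and in particular $n\le N$. We give the roots the same names in all blocks.

\paragraph{The data structure.}
For each block we store the ADO of $G'$ and an array with the answers to the bad queries. We also store one table, indexed by $Q$ and shared by all blocks. For a bad query, it gives the position of its answer in the arrays. For a good query $q$, it gives the names of the roots of $[\src,q]$ and $[\dst,q]$.

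\paragraph{Answering a set intersection query.}
The indices of the two sets determine a block and a query $q\in Q$ in constant time. If $q$ is bad, we read the stored answer. Otherwise we ask the ADO of the block for the distance between the two roots. By Lemma~\ref{lem:gap}, the estimate is at most $10\alpha(W+2h)+\beta$ if the sets intersect, and at least $(2L+2)W$ if they do not. By~\eqref{eq:W} we can tell these cases apart. The query time is $O(t(N))$.

\paragraph{Analysis.}
Since $\gamma<1/(D-1)$, we have $1+\gamma+D\gamma<3$. So the ADO of one block uses
\[
O(n^{1+\gamma})
=O\!\left(|Q|\cdot(g\theta)^{D\gamma}\Big(\frac{\theta\log N}{g}\Big)^{1+\gamma}\right)
=O\!\left(|Q|\cdot\frac{\theta^3\log^2N}{g^{\eta}}\right)
\]
space. By Lemma~\ref{lem:bad}, the array of the block has $O(|Q|/g)$ entries, which is within the same bound. Now $\theta^3=O(N^{3\varepsilon})$ and $g^\eta=\Omega(N^{5\varepsilon})$. Summing over all blocks gives $O(N^{2-2\varepsilon}\log^2N)=O(N^{2-\varepsilon})$ space. The shared table adds $O(|Q|)=O(N)$.
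\end{proof}

\subsection{Proofs of the Main Theorems}

In both proofs we may assume that $\gamma\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Suppose that such an ADO exists, and let $\varepsilon$ be given by Lemma~\ref{lem:reduction}. For every constant $c$ and all large $N$ we have $\log^cN\le N^\varepsilon$. So Problem~\ref{prob:si} with $|X|=\log^cN$ can be solved with constant query time and $O(N^{2-\varepsilon})$ space. This contradicts Hypothesis~\ref{hyp:const}.
\end{proof}

For the second theorem we first shrink the universe. Reductions of this kind are standard; see~\cite{GLP}.

\begin{proof}[Proof of Theorem~\ref{thm:subpoly}]
Suppose that such an ADO with $n^{o(1)}$ query time exists, and let $\varepsilon$ be given by Lemma~\ref{lem:reduction}. Consider at most $N$ sets of total size at most $N$. Call a set \emph{large} if it has more than $N^{\varepsilon/3}$ elements, and \emph{small} otherwise. There are at most $N^{1-\varepsilon/3}$ large sets. We tabulate the answers to all queries that involve a large set, using $O(N^{2-\varepsilon/3})$ space.

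Map the universe uniformly at random to a set $X$ of size $\lfloor N^\varepsilon\rfloor$. The images of two disjoint small sets intersect with probability at most $N^{2\varepsilon/3}/|X|=O(N^{-\varepsilon/3})$. Fix a map for which this happens to $O(N^{2-\varepsilon/3})$ pairs, and store these pairs in a static dictionary. Apply Lemma~\ref{lem:reduction} to the images of the small sets. Two small sets intersect if and only if their images intersect and the pair is not in the dictionary. The total space is $O(N^{2-\varepsilon/3})$ and the query time is $N^{o(1)}$. This contradicts Hypothesis~\ref{hyp:subpoly}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that worst-case set intersection reduces to approximate distance queries in sparse graphs at every constant stretch (Lemma~\ref{lem:reduction}). Under the set-intersection hypotheses, ADOs with stretch $\alpha$ and fast queries therefore need $n^{1+\Omega(1/\alpha)}$ space (Theorems~\ref{thm:const} and~\ref{thm:subpoly}), which matches the form of the Thorup--Zwick bound. It remains open to close the gap between our exponent $1+\frac1{30\alpha+11}$ and the exponent $1+\frac2{\alpha+1}$ of the best known ADOs.

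\begin{thebibliography}{99}
\small
\bibitem{ABF} A.~Abboud, K.~Bringmann and N.~Fischer. Stronger 3-SUM lower bounds for approximate distance oracles via additive combinatorics. STOC 2023.
\bibitem{ABKZ} A.~Abboud, K.~Bringmann, S.~Khoury and O.~Zamir. Hardness of approximation in P via short cycle removal: cycle detection, distance oracles, and beyond. STOC 2022. arXiv:2204.10465.
\bibitem{AGH} R.~Agarwal, P.~B. Godfrey and S.~Har-Peled. Faster approximate distance queries and compact routing in sparse graphs. arXiv:1201.2703, 2012.
\bibitem{AV} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem{CP} H.~Cohen and E.~Porat. On the hardness of distance oracle for sparse graph. arXiv:1006.1117, 2010.
\bibitem{Davis} M.~W. Davis. Buildings are CAT(0). In \emph{Geometry and Cohomology in Group Theory}, Cambridge University Press, 1998.
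\bibitem{DK} G.~Duchamp and D.~Krob. The lower central series of the free partially commutative group. \emph{Semigroup Forum} 45, 1992.
\bibitem{FKS} M.~L. Fredman, J.~Koml\'os and E.~Szemer\'edi. Storing a sparse table with $O(1)$ worst case access time. \emph{J. ACM} 31(3), 1984.
\bibitem{GKLP} I.~Goldstein, T.~Kopelowitz, M.~Lewenstein and E.~Porat. Conditional lower bounds for space/time tradeoffs. WADS 2017. arXiv:1706.05847.
\bibitem{GLP} I.~Goldstein, M.~Lewenstein and E.~Porat. On the hardness of set disjointness and set intersection with bounded universe. ISAAC 2019. arXiv:1910.00831.
\bibitem{Green} E.~R. Green. \emph{Graph Products of Groups}. PhD thesis, University of Leeds, 1990.
\bibitem{Hum} S.~P. Humphries. On representations of Artin groups and the Tits conjecture. \emph{J. Algebra} 169, 1994.
\bibitem{JX} C.~Jin and Y.~Xu. Removing additive structure in 3SUM-based reductions. STOC 2023.
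\bibitem{KR} A.~Kadria and L.~Roditty. A tight space lower bound for pivot-based distance oracles. arXiv:2610.29624, 2026.
\bibitem{KKR} T.~Kopelowitz, A.~Korin and L.~Roditty. On the space usage of approximate distance oracles with sub-2 stretch. ICALP 2024. arXiv:2310.12239.
\bibitem{LS} R.~C. Lyndon and P.~E. Schupp. \emph{Combinatorial Group Theory}. Springer, 1977.
\bibitem{Pat} M.~P\v{a}tra\c{s}cu. Unifying the landscape of cell-probe lower bounds. \emph{SIAM J. Comput.} 40(3), 2011.
\bibitem{PR} M.~P\v{a}tra\c{s}cu and L.~Roditty. Distance oracles beyond the Thorup--Zwick bound. FOCS 2010; \emph{SIAM J. Comput.} 43(1), 2014.
\bibitem{PRT} M.~P\v{a}tra\c{s}cu, L.~Roditty and M.~Thorup. A new infinity of distance oracles for sparse graphs. FOCS 2012.
\bibitem{Schwartz} J.~T. Schwartz. Fast probabilistic algorithms for verification of polynomial identities. \emph{J. ACM} 27(4), 1980.
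\bibitem{SVY} C.~Sommer, E.~Verbin and W.~Yu. Distance oracles for sparse graphs. FOCS 2009.
\bibitem{TZ} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM} 52(1), 2005.
\bibitem{Zippel} R.~Zippel. Probabilistic algorithms for sparse polynomials. EUROSAM 1979.
\end{thebibliography}

\end{document}
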